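\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmd}[thm]{Reminder}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\NE}{\overline{NE}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}

\title{Frobenius maps along subvarieties and\\ the cone theorem for $F$-pure varieties}
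\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to restrict a Frobenius map to a subvariety whose ideal need not be stable under it, with control over the degree of the result. We use this to prove Mori's cone theorem, with rational curves of bounded length, for $F$-pure pairs of every dimension and every prime characteristic. In particular, the cone of curves of the projective spectrum of a standard graded $F$-regular domain is generated by finitely many rational curves, whose degrees are bounded in terms of the $F$-pure threshold of the homogeneous maximal ideal.
\end{abstract}

\section{Introduction}\label{Section: Introduction}

We start by recalling how Frobenius maps on injective hulls give rise to geometric objects. Let $\KK$ be an algebraically closed field of prime characteristic $p$, let $R=\KK[x_0,\dots,x_r]$, let $I\subset R$ be a homogeneous prime and put $S=R/I$. Write $E_S$ for the injective hull of $\KK$ over $S$, and $q=p^e$. An $e$th \emph{Frobenius map} on $E_S$ is an additive map $\Theta$ satisfying $\Theta(sm)=s^q\Theta(m)$.

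Katzman's algorithms for test ideals \cite{Katzman} rest on two facts. After completing, every such $\Theta$ is given by an element $u\in(I^{[q]}:I)$. The annihilator in $E_S$ of an ideal $J\supseteq I$ is stable under $\Theta$ precisely when $uJ\subseteq J^{[q]}$; such a $J$ is called an \emph{$E_S$-ideal}. The Matlis dual of $\Theta$ is the map $F^e_*S\to S$ induced by $\Tr(u\,\cdot\,)$, where $\Tr$ is the standard generator of $\operatorname{Hom}_R(F^e_*R,R)$. For homogeneous $u$ it sheafifies to a map
\begin{equation}\label{eqn: Frobenius map}
\phi: F^e_*\cM\longrightarrow \OO_X
\end{equation}
on $X=\Proj S$, with $\cM$ invertible. Maps of the form (\ref{eqn: Frobenius map}) on a normal variety correspond to effective $\QQ$-divisors $\Delta$ with $(1-q)(K_X+\Delta)$ a divisor of $\cM$. An $E_S$-ideal defines a subscheme to which $\phi$ restricts, and this is Schwede's $F$-adjunction \cite{Schwede}.

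One of the main reasons for studying these maps is that test ideals and stable ideals behave like multiplier ideals and log canonical centres. They should therefore yield in characteristic $p$ the theorems which in characteristic zero come from Kodaira vanishing. The first of these is the cone theorem. It says that the part of the cone of curves on which $K_X+\Delta$ is negative is generated by a discrete set of rational curves $C$ with $-(K_X+\Delta)\cdot C\le 2\dim X$.

In characteristic $p$ this was proved by Mori for smooth $X$ and $\Delta=0$ \cite{Mori}, and Koll\'ar extended Mori's method to quotients of local complete intersections \cite{Kollar92}. Versions for threefold pairs are due to Keel \cite{Keel}, Cascini, Tanaka and Xu \cite{CTX} and Das and Waldron \cite{DW}, among others. The closest earlier work in arbitrary dimension is \cite{CTX}. It shows, for $(X,\Delta)$ strongly $F$-regular and $A$ ample, that $K_X+\Delta+A$ is ample whenever it is strictly nef, and it proves a rationality theorem for the nef threshold. It also produces rational curves when $K_X+\Delta+A$ is nef and not big. As far as we know, the existence of rational curves on all negative extremal rays, and the bound on their length, have been open in higher dimension for singular pairs, even strongly $F$-regular ones.

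\bigskip
Our main result, Theorem \ref{Theorem: cone theorem}, is a cone theorem for any projective variety equipped with Frobenius maps. The variety need not be normal. For pairs the theorem reads as follows.

\begin{thm}\label{Theorem: main}
Let $X$ be a normal projective variety of dimension $n$ over $\KK$, and let $\Delta$ be an effective $\QQ$-divisor such that $K_X+\Delta$ is $\QQ$-Cartier and $(X,\Delta)$ is $F$-pure. There is a countable set of rational curves $C_i\subseteq X$ with $0<-(K_X+\Delta)\cdot C_i\le 2n$ such that
$$\NE(X)=\NE(X)_{K_X+\Delta\ge0}+\sum_i\RR_{\ge0}[C_i].$$
For every ample $\RR$-divisor $A$, only finitely many of the classes $[C_i]$ are negative on $K_X+\Delta+A$.
\end{thm}

There is no restriction on $p$, on $n$ or on the Cartier index, and resolution of singularities is not used. Another consequence, Corollary \ref{Corollary: graded rings}, concerns graded rings in which all ideals are tightly closed: the cone of curves of $\Proj S$ is then generated by finitely many rational curves of explicitly bounded degree. This complements the recent theorem of Jovinelly, Lehmann and Riedl that globally $F$-regular varieties are rationally chain connected \cite{JLR-RCC}.

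The key step is Theorem \ref{Theorem: subadjunction}, which bounds the canonical class of a subvariety $V$ that is not assumed to be stable under any Frobenius map. In characteristic zero one raises the boundary until a log canonical centre appears, and then applies subadjunction. The literal translation of this is to multiply $u$ by powers of an element until a new $E_S$-ideal appears, and it can fail (Example \ref{Example: no stable ideal}). Instead we fix $V$, compose $\phi$ with $\OO_X\to\OO_V$, and shrink only the \emph{source} of the resulting map, one divisor at a time, until it is supported on $V$.

Cutting down by successive largest powers of sections is an idea of \cite{CTX}, where it is used to isolate a point. The emphasis on subvarieties on which a nef divisor is not big comes from \cite{Keel}. Applying bend-and-break to such a subvariety after bounding its canonical class follows Kawamata \cite{Kawamata}, and the final convex geometry is standard (cf.~\S3.3 in \cite{KM}). We do not prove that the extremal rays can be contracted, we do not treat log terminal pairs which fail to be $F$-pure, and we do not extend the algorithms of \cite{Katzman}.

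\bigskip
Throughout this paper $X$ is a variety of dimension $n$, that is, an integral projective scheme over $\KK$. Subvarieties are closed and integral, and a rational curve is a curve whose normalization is $\mathbb{P}^1$. A \emph{class} is an element of the real N\'eron--Severi space $N^1(X)$, and $[\cL]$ is the class of a line bundle $\cL$. We write $\NE(X)$ for the closed cone of curves. We shall use the following known results, all valid in characteristic $p$.

\begin{rmd}\label{Reminder}
\begin{enumerate}
\item[(a)] (Kleiman; cf.~Theorem 1.18 and Corollary 1.19 in \cite{KM}.) A class is ample if and only if it is positive on $\NE(X)\setminus\{0\}$. If $A$ is ample and $b\in\RR$, then $\{z\in\NE(X)\,|\,A\cdot z\le b\}$ is compact and contains only finitely many classes of curves.
\item[(b)] (\cite{CP}; see also \cite{Birkar}.) Let $H$ be a nef class. Its restriction to a subvariety $Z$ is big if and only if $H^{\dim Z}\cdot Z>0$, and $H$ is ample if and only if this holds for all $Z$ of positive dimension.
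\item[(c)] (Miyaoka and Mori \cite{MM}; cf.~Theorem II.5.8 in \cite{Kollar96}.) Let $Y$ be a projective variety, $M$ a nef class on $Y$ and $B$ a smooth projective curve in the smooth locus of $Y$ with $K_Y\cdot B<0$. Through each point of $B$ there is a rational curve $C$ with
$$M\cdot C\le 2\dim Y\,\frac{M\cdot B}{-K_Y\cdot B}.$$
\end{enumerate}
\end{rmd}

Section \ref{Section: split classes} introduces the classes to which our theorems apply. Section \ref{Section: restriction} restricts Frobenius maps to subvarieties, and section \ref{Section: cone} uses this to produce rational curves and prove the cone theorem. Section \ref{Section: applications} contains the applications to $F$-pure pairs and graded rings.

\section{Basic properties of split classes}\label{Section: split classes}

All we shall need to know about $K_X+\Delta$ is that it is a limit of normalized degrees of Frobenius maps.

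\begin{defi}
Let $x$ be a point of the scheme $X$. A class $N$ is \emph{split at $x$} if there are integers $e_j\to\infty$, line bundles $\cM_j$ and $\OO_X$-linear maps $\phi_j:F^{e_j}_*\cM_j\to\OO_X$, surjective at $x$, such that $-[\cM_j]/p^{e_j}\to N$.
\end{defi}

Following Hara and Watanabe \cite{HW}, we call a pair $(X,\Delta)$, with $X$ normal and $\Delta$ an effective $\QQ$-divisor, \emph{$F$-pure at $x$} if
$$\OO_{X,x}\to F^e_*\OO_X(\lfloor(p^e-1)\Delta\rfloor)_x$$
splits for infinitely many $e$. This is the weakest of the usual variants: it holds for sharply $F$-pure pairs and for strongly $F$-regular pairs.

\begin{prop}\label{Proposition: split classes}
\begin{enumerate}
\item[(a)] If $e\ge1$ and $\phi:F^e_*\cM\to\OO_X$ is surjective at $x$, then $-[\cM]/(p^e-1)$ is split at $x$.
\item[(b)] If $K_X+\Delta$ is $\QQ$-Cartier and $(X,\Delta)$ is $F$-pure at $x$, then $K_X+\Delta$ is split at $x$.
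\item[(c)] If $N$ is split at $x$ and $D$ is nef, then $N+D$ is split at $x$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $q=p^e$. The $j$th iterate of $\phi$ is a map $F^{je}_*\cM^{\otimes(1+q+\dots+q^{j-1})}\to\OO_X$ which is surjective at $x$, and (a) follows.

For (b), choose $m\geq 1$ such that $m\Delta$ is integral and $m(K_X+\Delta)$ is Cartier. Choose a line bundle $\cA$ such that $\OO_X(-bK_X-\lfloor b\Delta\rfloor)\otimes\cA$ is globally generated for all $0\le b<m$. Take an $e$ for which the splitting exists, write $q-1=am+b$ with $0\le b<m$, and put
$$\cM=\OO_X(-am(K_X+\Delta))\otimes\cA^{-1}.$$
Duality for the Frobenius morphism gives
$$\sHom\Big(F^e_*\big(\OO_X(\lfloor(q-1)\Delta\rfloor)\otimes\cM\big),\OO_X\Big)\cong F^e_*\big(\OO_X(-bK_X-\lfloor b\Delta\rfloor)\otimes\cA\big),$$
and this is generated by global sections as an $F^e_*\OO_X$-module. After trivializing $\cM$ at $x$, the splitting therefore has the form $\sum_i\phi_i(f_i\,\cdot\,)$ with $\phi_i$ global and $f_i\in\OO_{X,x}$. It sends $1$ to $1$, so some $\phi_i(f_i)$ is a unit. The restriction of that $\phi_i$ to $F^e_*\cM$ is surjective at $x$. Finally, $-[\cM]/q\to K_X+\Delta$ as $e\to\infty$.

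To prove (c), notice that the set of classes split at $x$ is closed, by a diagonal argument. So we may assume that $D=[\cA]/m$ with $\cA$ very ample. Pick a section $h$ of $\cA$ which does not vanish at $x$, and replace $\phi_j$ with $\phi_j(h^{\lfloor p^{e_j}/m\rfloor}\,\cdot\,)$.
\end{proof}

\section{Restricting Frobenius maps to subvarieties}\label{Section: restriction}

In this section we fix a subvariety $V\subseteq X$ of dimension $d\ge1$, with generic point $\eta$. We say that a reduced closed subscheme $Y\subseteq X$ \emph{surrounds} $V$ if it is non-empty and each of its irreducible components contains $V$. If $Y$ surrounds $V$ and $Y\neq V$, then each component contains $V$ strictly.

We shall study $\OO_X$-linear maps
$$\psi:F^e_*(\cM|_Y)\longrightarrow\OO_V,$$
where $\cM$ is a line bundle on $X$. Since $\OO_V$ is torsion-free, $\psi$ kills a coherent subsheaf as soon as it kills its stalk at $\eta$.

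\begin{lem}\label{Lemma: cutting}
Let $Y\neq V$ surround $V$. Let $\cG$ be a line bundle on $X$, and let $g\in H^0(Y,\cG|_Y)$ vanish on $V$ but on no component of $Y$. Let $Y'$ be the union of those components of the zero set of $g$ which contain $V$. Then $Y'$ surrounds $V$, $\dim Y'<\dim Y$, and there is a line bundle $\cA$ on $X$ with the following property.

For all $e$ and $\cM$, if there is a non-zero map $F^e_*(\cM|_Y)\to\OO_V$, then for some $0\le a<p^e$ there is a non-zero map
$$F^e_*\big((\cM\otimes\cG^{-a}\otimes\cA^{-1})|_{Y'}\big)\longrightarrow\OO_V .$$
\end{lem}

\begin{proof}
The first two assertions are clear. Write $\OO=\OO_{Y,\eta}$, let $\fr\subset\OO_Y$ be the ideal sheaf of $Y'$, and trivialize all line bundles at $\eta$. Then $\fr_\eta=\sqrt{g\OO}$, so $\fr_\eta^b\subseteq g\OO$ for some $b\ge1$. Choose $\cA$ so that $\fr^i\otimes\cA$ is globally generated for all $0\le i<b$. These choices do not depend on $e$ or $\cM$.

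Let $\psi:F^e_*(\cM|_Y)\to\OO_V$ be non-zero and put $q=p^e$. Its stalk at $\eta$ is a non-zero additive map $\psi:\OO\to\KK(V)$ with $\psi(f^qy)=f|_V\,\psi(y)$. As $g|_V=0$, we have $\psi(g^q\OO)=0$. So there is a largest $a\ge0$ with $\psi(g^a\OO)\ne0$, and $a<q$.

Now $\psi(g^a\fr_\eta^b)\subseteq\psi(g^{a+1}\OO)=0$, so there is a largest $i\ge0$ with $\psi(g^a\fr^i_\eta)\neq0$, and $i<b$. Since $\fr^i\otimes\cA$ is globally generated, it has a global section $h$ with $\psi(g^ah\OO)\ne0$. The map
$$\psi(g^ah\,\cdot\,):F^e_*\big((\cM\otimes\cG^{-a}\otimes\cA^{-1})|_Y\big)\longrightarrow\OO_V$$
is non-zero, and it kills $\fr_\eta$ because $h\fr_\eta\subseteq\fr_\eta^{i+1}$. Hence it factors through the restriction to $Y'$.
\end{proof}

The next lemma supplies the sections $g$.

\begin{lem}\label{Lemma: sections}
Let $Y\ne V$ surround $V$, and let $H$ be a class whose restriction to each component of $Y$ is big. There exist $\cG$ and $g$ as in Lemma \ref{Lemma: cutting}, and an integer $m\geq 1$, such that $mH-[\cG]$ is ample.
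\end{lem}

\begin{proof}
Bigness is an open condition, so there is a rational class $G$ such that $H-G$ is ample and $G$ is big on every component of $Y$. Choose $m_0\ge1$ and a line bundle $\cG_0$ with $[\cG_0]=m_0G$.

For a component $Z$ of $Y$, let $\mathcal{J}_Z\subset\OO_Y$ be the ideal sheaf of the union of $V$ and the other components. It maps isomorphically onto a non-zero ideal sheaf of $\OO_Z$. As $\cG_0|_Z$ is big, Kodaira's lemma gives a non-zero section $g_Z$ of $\mathcal{J}_Z\otimes\cG_0^{l}$ for all sufficiently large and divisible $l$. Take one $l$ which works for all $Z$, and put $\cG=\cG_0^l$, $m=lm_0$ and $g=\sum_Zg_Z$.
\end{proof}

We can now bound the canonical class of $V$.

\begin{thm}\label{Theorem: subadjunction}
Let $N$ be a class which is split at $\eta$, and let $H$ be a class which is big on every subvariety of $X$ strictly containing $V$. Let $\nu:\widetilde V\to V$ be the normalization. There is a real number $\lambda\ge0$ such that
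$$K_{\widetilde V}\cdot D^{d-1}\le\nu^*(N+\lambda H)\cdot D^{d-1}$$
for every ample class $D$ on $\widetilde V$.
\end{thm}

\begin{proof}
Starting from $Y_0=X$, Lemmas \ref{Lemma: sections} and \ref{Lemma: cutting} produce a chain
$$X=Y_0\supsetneq Y_1\supsetneq\dots\supsetneq Y_l=V$$
of subschemes surrounding $V$. The $i$th step comes with line bundles $\cG_i$ and $\cA_i$ and an integer $m_i$ such that $m_iH-[\cG_i]$ is ample. (If $V=X$, then $l=0$.) We also fix a line bundle $\cA_0$ on $X$ and a non-zero section $c$ of $\mathfrak{c}\otimes\cA_0$, where $\mathfrak{c}\subseteq\OO_V$ is the conductor of $\nu$.

Let $\phi:F^e_*\cM\to\OO_X$ be surjective at $\eta$ and put $q=p^e$. The composition of $\phi$ with $\OO_X\to\OO_V$ is non-zero. Applying Lemma \ref{Lemma: cutting} $l$ times, we obtain integers $0\le a_i<q$ and a non-zero map
$$\psi:F^e_*(\cL|_V)\to\OO_V,\qquad\text{where }\ \cL=\cM\otimes\bigotimes_{i=1}^l\big(\cG_i^{-a_i}\otimes\cA_i^{-1}\big).$$

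Multiplication by $c$ maps $\nu_*\nu^*(\cL\otimes\cA_0^{-1})$ into $\cL|_V$. Hence $\psi(c\,\cdot\,)$ defines a map
$$F^e_*\nu^*(\cL\otimes\cA_0^{-1})\to\OO_{\widetilde V}.$$
At the generic point this map is non-zero and $\KK(V)$-linear, so it is $\OO_{\widetilde V}$-linear. By duality for Frobenius, on the smooth locus of $\widetilde V$ it corresponds to a non-zero section of $\omega^{1-q}\otimes\nu^*(\cL^{-1}\otimes\cA_0)$. The singular locus has codimension at least two, so the closure of the divisor of this section is an effective Weil divisor in the same class. Intersecting it with $D^{d-1}$ gives
$$(q-1)K_{\widetilde V}\cdot D^{d-1}\le\nu^*\Big(-[\cM]+\sum_{i=1}^la_i[\cG_i]+\sum_{i=0}^l[\cA_i]\Big)\cdot D^{d-1}.$$

Now let $\phi$ run through a sequence of maps showing that $N$ is split at $\eta$. After passing to a subsequence, each $a_i/q$ converges to some $t_i\in[0,1]$. The $\cA_i$ are fixed, so dividing by $q$ and taking the limit yields
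$$K_{\widetilde V}\cdot D^{d-1}\le\nu^*\Big(N+\sum_{i=1}^lt_i[\cG_i]\Big)\cdot D^{d-1}.$$
As each $m_iH-[\cG_i]$ is ample, we may take $\lambda=\sum_it_im_i$.
\end{proof}

The following local example shows why we do not insist that the intermediate maps take values in $\OO_{Y_i}$.

\begin{ex}\label{Example: no stable ideal}
Let $R=\KK[x,y,z]$, $P=(y,z)$ and $g=y^p-xz^p$, and fix $q=p^e$ with $e\geq 1$.

If $a\ge q/p$, then $g^a\in P^{[q]}$, so $\Tr(g^a\,\cdot\,)$ induces the zero map on $R/P$. If $a<q/p$, then $g^az$ contains the monomial $y^{pa}z$, so $g^aP\nsubseteq P^{[q]}$, and also $g^{a+1}\notin g^qR$. Thus before the threshold neither $P$ nor $gR$ is stable, and after it nothing survives on $R/P$.

Nevertheless, for $a=q/p-1$ the composition of $\Tr(g^a\,\cdot\,)$ with $R\to R/P$ is non-zero and factors through $F^e_*(R/gR)$, as in Lemma \ref{Lemma: cutting}.
\end{ex}

\section{Rational curves and the cone theorem}\label{Section: cone}

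Let $H$ be a nef class. We call a subvariety $V$ of positive dimension \emph{$H$-null} if $H^{\dim V}\cdot V=0$. By Reminder \ref{Reminder}(b), $H$-null subvarieties exist unless $H$ is ample. If $V$ is maximal among them, then $H$ is big on every subvariety strictly containing $V$.

\begin{thm}\label{Theorem: rational curves}
Let $N$ be a class and $A$ an ample class such that $H=N+A$ is nef. Let $V$ be a maximal $H$-null subvariety, and assume that $N$ is split at its generic point. Then every point of a dense open subset of $V$ lies on a rational curve $C\subseteq V$ with
$$H\cdot C=0\qquad\text{and}\qquad 0<-N\cdot C=A\cdot C\le2\dim V .$$
\end{thm}

\begin{proof}
Put $d=\dim V$. Only finitely many classes of curves $C$ on $X$ satisfy $A\cdot C\le2d+1$. So we can choose $0<\theta<1$ and $t>0$ such that, for every curve $C$,
\begin{equation}\label{eqn: gap}
(A+tH)\cdot C\le2d+\theta\quad\Longrightarrow\quad H\cdot C=0\ \text{ and }\ A\cdot C\le2d .
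\end{equation}

We use the same letters for the pull-backs of classes to the normalization $\widetilde V$, where $A$ is still ample. For an ample class $D$ on $\widetilde V$ write
$$\rho(D)=\frac{H\cdot D^{d-1}}{A\cdot D^{d-1}}\ge0 .$$
We claim that $\rho(D)$ can be made arbitrarily small. The numbers $c_i=H^i\cdot A^{d-i}$, computed on $\widetilde V$, are non-negative, with $c_0>0$ and $c_d=0$. Let $\kappa<d$ be the largest index with $c_\kappa>0$. For $D=H+\varepsilon A$ we have
$$A\cdot D^{d-1}\ge c_\kappa\,\varepsilon^{d-1-\kappa}\qquad\text{and}\qquad H\cdot D^{d-1}=\sum_{i<\kappa}\binom{d-1}{i}c_{i+1}\,\varepsilon^{d-1-i}=O(\varepsilon^{d-\kappa}).$$
Letting $\varepsilon\to0$ proves the claim.

Let $\lambda$ be given by Theorem \ref{Theorem: subadjunction}. The function $\rho$ is continuous and invariant under scaling, so there is a very ample divisor $D$ on $\widetilde V$ for which $\rho=\rho(D)$ satisfies
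$$(1+\lambda)\rho<1\qquad\text{and}\qquad 2d\,\frac{1+t\rho}{1-(1+\lambda)\rho}\le2d+\theta .$$
Let $B$ be the intersection of $d-1$ general members of $|D|$, or $B=\widetilde V$ if $d=1$. It is a smooth curve in the smooth locus of $\widetilde V$, and such curves cover a dense open subset of $\widetilde V$. Since $N=H-A$, Theorem \ref{Theorem: subadjunction} gives
$$-K_{\widetilde V}\cdot B\ge\big(A-(1+\lambda)H\big)\cdot B=\big(1-(1+\lambda)\rho\big)\,A\cdot B>0 .$$

Now apply Reminder \ref{Reminder}(c) with $M=A+tH$. Through each point of $B$ there is a rational curve $\widetilde C$ with
$$(A+tH)\cdot\widetilde C\le2d\,\frac{1+t\rho}{1-(1+\lambda)\rho}\le2d+\theta .$$
Its image $C$ in $V$ is a rational curve with $(A+tH)\cdot C\le(A+tH)\cdot\widetilde C$, and the theorem follows from (\ref{eqn: gap}).
\end{proof}

For a closed subset $\Sigma\subseteq X$, let $\NE(X)_\Sigma$ be the closed subcone of $\NE(X)$ generated by the curves contained in $\Sigma$.

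\begin{thm}\label{Theorem: cone theorem}
Let $N$ be a class which is split at every point outside a closed subset $\Sigma\subseteq X$. Let $\mathcal{C}$ be the set of numerical classes of rational curves $C\subseteq X$ with $0<-N\cdot C\le2n$.
\begin{enumerate}
\item[(a)] For every ample class $A$, the set $\mathcal{C}_A=\{z\in\mathcal{C}\,|\,(N+A)\cdot z<0\}$ is finite, and
$$\NE(X)=\NE(X)_{N+A\ge0}+\NE(X)_\Sigma+\sum_{z\in\mathcal{C}_A}\RR_{\ge0}\,z .$$
\item[(b)] $\displaystyle\NE(X)=\NE(X)_{N\ge0}+\NE(X)_\Sigma+\sum_{z\in\mathcal{C}}\RR_{\ge0}\,z$.
\end{enumerate}
\end{thm}

\begin{proof}
Every $z\in\mathcal{C}_A$ satisfies $A\cdot z<2n$, so $\mathcal{C}_A$ is finite. Let $W$ be the right-hand side in (a). It is a finite sum of closed subcones of a closed cone with a compact slice, hence it is closed.

Suppose that $W\ne\NE(X)$. Then some class $D$ is non-negative on $W$ and negative somewhere on $\NE(X)$. After adding a small multiple of $A$ we may assume that $D$ is positive on $W\setminus\{0\}$. Let $s>0$ be the smallest number for which $H=D+sA$ is nef. Then $H$ is not ample, and
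\begin{equation}\label{eqn: positive}
H\cdot z>0\quad\text{for all }z\in W\setminus\{0\}.
\end{equation}

If $0\neq z\in\NE(X)$ and $H\cdot z=0$, then $z\notin W$, so $(N+A)\cdot z<0$ and in particular $-N\cdot z>0$. The open sets $\{aH-N>0\}$ of a compact slice of $\NE(X)$ therefore increase with $a$ and cover the slice. So $aH-N$ is ample for large $a$. Replacing $H$ with $aH$, we may assume that $H-N$ is ample.

Let $V$ be a maximal $H$-null subvariety. If $V$ were contained in $\Sigma$, then (\ref{eqn: positive}) and Kleiman's criterion would show that $H|_V$ is ample, which it is not. So $N$ is split at the generic point of $V$. Theorem \ref{Theorem: rational curves}, applied with the ample class $H-N$, gives a rational curve $C$ with $H\cdot C=0$ and $[C]\in\mathcal{C}$. We saw above that $H\cdot C=0$ forces $(N+A)\cdot C<0$. Thus $[C]\in\mathcal{C}_A\subseteq W$, contradicting (\ref{eqn: positive}). This proves (a).

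The cone $\NE(X)$ is the sum of its extremal rays, so for (b) it is enough to consider an extremal ray on which $N$ is negative. Choose an ample class $A$ such that $N+A$ is also negative on it. Decompose a generator of the ray as in (a). By extremality all the summands lie on the ray, so the first summand is zero. Hence the ray either lies in $\NE(X)_\Sigma$ or is spanned by an element of $\mathcal{C}_A$.
\end{proof}

\section{Applications to $F$-pure pairs and graded rings}\label{Section: applications}

Theorem \ref{Theorem: main} is the case $N=K_X+\Delta$, $\Sigma=\emptyset$ of Theorem \ref{Theorem: cone theorem}; the hypothesis holds by Proposition \ref{Proposition: split classes}(b). We next record its numerical consequences. For strongly $F$-regular pairs, the rationality in (a) and the $\QQ$-divisor case of (c) are proved in \cite{CTX}.

\begin{cor}\label{Corollary: thresholds}
Let $(X,\Delta)$ be as in Theorem \ref{Theorem: main}, and let $m(K_X+\Delta)$ be Cartier, with $m\geq 1$.
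\begin{enumerate}
\item[(a)] Let $A$ be an ample Cartier divisor, and assume that $K_X+\Delta$ is not nef. The smallest $t$ for which $K_X+\Delta+tA$ is nef has the form $a/(mb)$, with $a$ and $b$ positive integers and $a\le2nm$. In particular, $K_X+\Delta+2nA$ is nef and $K_X+\Delta+(2n+1)A$ is ample.
\item[(b)] If $X$ contains no rational curves, then $K_X+\Delta$ is nef.
\item[(c)] Let $A$ be an ample $\RR$-divisor. If $K_X+\Delta+A$ has positive degree on every rational curve, then it is ample.
\end{enumerate}
\end{cor}

\begin{proof}
In (a) the class $K_X+\Delta+tA$ is nef and not ample, and $t>0$. Theorem \ref{Theorem: rational curves} gives a curve $C$ with $tA\cdot C=-(K_X+\Delta)\cdot C\le2n$. Take $a=-m(K_X+\Delta)\cdot C$ and $b=A\cdot C$.

Part (b) is immediate from Theorem \ref{Theorem: main}. In (c), Theorem \ref{Theorem: main} shows that $K_X+\Delta+A$ is nef. If it were not ample, Theorem \ref{Theorem: rational curves} would give a rational curve of degree zero.
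\end{proof}

The bound on the length also shows that a single $F$-pure threshold can certify nefness.

\begin{cor}\label{Corollary: nefness}
Let $X$ be normal with $K_X$ $\QQ$-Cartier, and let $L$ be a Cartier divisor such that $cL-K_X$ is nef for some $c\in\RR$. Assume that $(X,\lambda\Gamma)$ is $F$-pure for some effective $\QQ$-Cartier $\QQ$-divisor $\Gamma\equiv L$ and some rational $\lambda\ge0$ with $\lambda+c>2n$. Then $L$ is nef.
\end{cor}

\begin{proof}
By Proposition \ref{Proposition: split classes}(b) and (c), the class
$$N=(K_X+\lambda\Gamma)+(cL-K_X)=(\lambda+c)L$$
is split everywhere. If $L$ is not nef, Theorem \ref{Theorem: cone theorem} gives a curve $C$ with $0<-(\lambda+c)L\cdot C\le2n$. This is impossible, since $L\cdot C$ is an integer.
\end{proof}

This applies to every Cartier divisor when $-K_X$ is nef, with $c=0$, and to $L=-K_X$ when $K_X$ is Cartier, with $c=-1$. The next example shows that the term $\NE(X)_\Sigma$ in Theorem \ref{Theorem: cone theorem} is needed as soon as $F$-purity fails.

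\begin{ex}
Let $X$ be a ruled surface over an elliptic curve, with a section $C_0$ of negative self-intersection, and let $\Delta=cC_0$. The pair $(X,\Delta)$ is $F$-pure exactly when $c\le1$, and
$$(K_X+\Delta)\cdot C_0=(c-1)\,C_0^2 .$$
So for every $c>1$ the extremal ray spanned by $C_0$ is negative. The only curve whose class lies on this ray is $C_0$, which is not rational.
\end{ex}

We conclude by returning to the graded domain $S=R/I$ of section \ref{Section: Introduction}, with homogeneous maximal ideal $\fm$. If $S$ is $F$-pure, let $\nu_e$ be the largest degree of a form $f$ for which the map $S\to F^e_*S$, $1\mapsto f$, splits. The \emph{$F$-pure threshold} of $\fm$ is $\fpt(\fm)=\lim_e\nu_e/p^e$ (cf.~\cite{TW} and \cite{DN}). We do not assume that $S$ is normal or $\QQ$-Gorenstein.

\begin{cor}\label{Corollary: graded rings}
Let $X=\Proj S$ have dimension $n\ge1$, and let $\delta>0$. Assume that one of the following holds.
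\begin{enumerate}
\item[(a)] $E_S$ has a Frobenius map given by a form $u\in(I^{[q]}:I)$, with $q>1$ and $\deg u=(q-1)(r+1-\delta)$, such that $u\notin P^{[q]}$ for every homogeneous prime $P\supseteq I$ other than $(x_0,\dots,x_r)$.
\item[(b)] $S$ is $F$-pure and $\fpt(\fm)=\delta$.
\end{enumerate}
Then $\NE(X)$ is generated by finitely many rational curves, each of degree at most $2n/\delta$ in $\mathbb{P}^r$. If every ideal of $S$ is tightly closed, then (b) holds for some $\delta>0$.
\end{cor}

\begin{proof}
We first show that $N=-\delta[\OO_X(1)]$ is split everywhere.

In case (a), the map $\Tr(u\,\cdot\,)$ sends forms of degree $(q-1)(r+1)-\deg u=(q-1)\delta$ to forms of degree zero. So it induces a map $F^e_*\OO_X((q-1)\delta)\to\OO_X$. Its image is the ideal sheaf defined by the smallest ideal $J\subseteq R$ with $u\in J^{[q]}$ (the ideal $I_e(uR)$ of \cite{Katzman}). By assumption $J$ has no zeros on $X$, and Proposition \ref{Proposition: split classes}(a) applies.

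In case (b), take a form $f$ of degree $\nu_e$ and a homogeneous map $F^e_*S\to S$ which sends $f$ to $1$. It induces a surjection $F^e_*\OO_X(\nu_e)\to\OO_X$, and $-\nu_e[\OO_X(1)]/p^e\to N$.

Now apply Theorem \ref{Theorem: cone theorem}(a) with $\Sigma=\emptyset$ and $A=-N/2$. Since $-(N+A)$ is ample, $\NE(X)_{N+A\ge0}=0$, and the first assertion follows.

Finally, if every ideal of $S$ is tightly closed, then $S$ is strongly $F$-regular by Lyubeznik and Smith \cite{LS}. So for a non-zero linear form $f$ there are a $q=p^e>1$ and a map $F^e_*S\to S$ sending $f$ to $1$. Its $j$th iterate sends $f^{1+q+\dots+q^{j-1}}$ to $1$, whence $\fpt(\fm)\ge1/(q-1)>0$.
\end{proof}

\end{document}
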